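\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cN}{\mathcal N}
\newcommand{\cX}{\mathcal X}
\newcommand{\La}{\Lambda}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\dist}{\operatorname{dist}}

\title{Aperiodic Quasi-Attractors with Positive Entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Bonatti and D\'iaz showed that a $C^1$-generic diffeomorphism may have quasi-attractors without periodic points. Their examples are adding machines. We prove that aperiodic quasi-attractors can be chaotic. On every closed manifold of dimension at least $4$, and for every $c>0$, there is an open set of diffeomorphisms whose generic elements have uncountably many aperiodic quasi-attractors of topological entropy at least $c$. All of them contain continua of a definite diameter.

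The proof rests on a perturbation which, inside a homoclinic class without dominated splitting, makes the stable and unstable hypersurfaces of a normally hyperbolic set coincide along a piece of macroscopic width.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed manifold. A property is \emph{$C^1$-generic} if it holds on a residual subset of $\Diff^1(M)$. A \emph{quasi-attractor} of $f$ is a chain recurrence class with a basis of neighbourhoods $U$ such that $f(\overline U)\subset U$. For a generic diffeomorphism, the $\omega$-limit set of a generic point is a quasi-attractor~\cite{BC1}. A basic problem of the theory is therefore to describe these sets and to count them.

A chain recurrence class of a generic diffeomorphism is either a homoclinic class or is \emph{aperiodic}, that is, it has no periodic point~\cite{BC1}. There are at most countably many homoclinic classes. Far from homoclinic tangencies every quasi-attractor is one of them~\cite{Y}, and in the partially hyperbolic case with one-dimensional centre the quasi-attractors are finite in number~\cite{CPS}.

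Without domination the picture changes. There may be infinitely many sinks~\cite{BDP}, and Bonatti and D\'iaz~\cite{BD} found generic diffeomorphisms with uncountably many aperiodic quasi-attractors. These are intersections of nested periodic balls whose diameters tend to zero. They are thus adding machines: totally disconnected, equicontinuous, and of zero entropy.

Whether aperiodic classes can carry richer dynamics is a question that goes back to that work; it is discussed in the introduction of~\cite{Gou}. The perturbation techniques inside homoclinic classes developed in~\cite{Gou,BCDG} led to aperiodic classes with non-zero Lyapunov exponents~\cite{BCS}, and to expansive, non-minimal and non-transitive ones~\cite{BS}. These examples are of saddle type. For quasi-attractors one could still hope for a simple alternative: either the class is a homoclinic class, or it is very small and has zero entropy. We show that there is no such alternative.

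The obstacle is specific to attractors. A saddle class may select a Cantor set of orbits and let the others escape. A quasi-attractor with positive entropy contains whole continua of a definite size. To separate it from the surrounding periodic orbits, an arbitrarily small perturbation has to control every point of these continua at once. This is a condition of infinite codimension.

\subsection{Statement of results}

\begin{theorem}\label{t.main}
Let $M$ be a closed manifold of dimension at least $4$ and let $c>0$. There are a non-empty open set $\cU\subset\Diff^1(M)$ and $\kappa>0$ such that every generic $f\in\cU$ has continuum many pairwise disjoint quasi-attractors $Q$ with the following properties:
\begin{itemize}
\item $Q$ contains no periodic point;
\item $h_{\rm top}(f|_Q)\ge c$;
\item $Q$ contains a continuum of diameter at least $\kappa$.
\end{itemize}
One can also require that $f$ contract volume on a neighbourhood of these sets.
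\end{theorem}

In particular, a generic diffeomorphism may have uncountably many quasi-attractors above a given level of entropy. Unlike Newhouse sinks, they do not shrink as they accumulate.

Surfaces behave differently. A $C^\infty$ surface diffeomorphism has only finitely many homoclinic classes above any positive level of entropy~\cite{BuCS}. Shinohara~\cite{Sh} has recently announced that the aperiodic compact invariant sets of a $C^1$-generic surface diffeomorphism are totally disconnected, as a step in a proposed proof of the density of hyperbolicity.

Several ingredients of the proof are known. Iterating a property that reproduces itself inside a smaller region is the method of~\cite{BD,BCDG,BS}. Flattening a homoclinic tangency and then adding a small oscillation is due to Newhouse~\cite{N}; see also~\cite{BCF}. We control derivatives with the homotheties of~\cite{BDP}. The new step is to flatten a piece of macroscopic width, by first collapsing it along the stable manifold of a saddle, and to do so in a way that can be repeated with almost no loss of entropy.

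\subsection{Statement of the main perturbation proposition}\label{s.defs}

Here $\dim M=4$. The \emph{index} of a hyperbolic periodic point is its stable dimension. We write $h(f,K,\kappa)$ for the upper exponential growth rate, in $N$, of the largest cardinality of an $(N,\kappa)$-separated subset of $K$.

For $w=(z,u,s)\in\RR^2\times\RR\times\RR$ put $|w|=\max(|z|,|u|,|s|)$, and consider the cones
$$C^u=\{|u|=|w|\},\qquad C^s=\{|s|=|w|\}.$$
A \emph{box} is a set $B=D\times I\times J$, where $D\subset\RR^2$ is the closed unit disc and $I,J$ are compact intervals. It is identified with a subset of $M$ by a $C^1$ chart defined on a neighbourhood of it. Its two \emph{faces} are the components of $D\times\partial I\times J$. A \emph{wall} is the graph of a $C^1$ function $u=\gamma(z,s)$ from $D\times J$ to $I$ with Lipschitz constant less than $1$.

\begin{definition}
A \emph{branch} of a diffeomorphism $F$ in $B$ is the region $P$ between two disjoint walls that do not meet the faces, such that:
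\begin{itemize}
\item[(B1)] $F(P)\subset\Int D\times I\times\Int J$, and the two walls are mapped into opposite faces.
\item[(B2)] If $x\in P$, $w\in C^u\setminus\{0\}$ and $DF(x)w=(z,u,s)$, then $|u|>2\max(|w|,|z|,|s|)$.
\item[(B3)] There are $L>1$, $\sigma<1/L$ and $\theta<1/2$ such that $F$ is $L$-Lipschitz on $P$ and, whenever $x,y\in P$ and $F(x)-F(y)\in C^s$, the vector $x-y=(z,u,s)$ satisfies
$$\max(|z|,|u|)\le\theta|s|,\qquad |F(x)-F(y)|\le\sigma|s|.$$
\end{itemize}
\end{definition}

Given a branch $P_0$, let $\La^+$ be the set of points whose forward $F$-orbit stays in $P_0$, and $\La^-$ the set of points of $B$ all of whose negative iterates are in $P_0$. Put $\La=\La^+\cap\La^-$. For a fixed point $p\in\La$, let $W^s_B(p)$ be the set of points of $\La^+$ whose forward orbit converges to $p$, and define $W^u_B(p)\subset\La^-$ symmetrically.

\begin{definition}
A \emph{seed of type $(c,\kappa)$} for $f$ consists of a box $B$, two disjoint branches $P_0,P_1$ of an iterate $F=f^n$, and two hyperbolic fixed points $p,q\in P_0$ of $F$, such that:
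\begin{itemize}
\item[(S1)] $p$ has index $3$ and a pair of non-real eigenvalues, $q$ has index $2$, and $W^u_B(q)$ meets $W^s_B(p)$.
\item[(S2)] $F(P_1)\cap\La^+\subset W^s_B(p)$.
\item[(S3)] $q$ belongs to a transitive hyperbolic set $K\subset\La$ of $F$, and $h(f,K,\kappa')>c$ for some $\kappa'>\kappa$.
\item[(S4)] For every $g$ near $f$, the continuations of $p$ and $q$ lie in the same chain recurrence class of $g$, and this class has no dominated splitting.
\end{itemize}
We also ask that $B$ lie in an oriented open set $U$ with $f(\overline U)\subset U$, on which $f$ preserves orientation.
\end{definition}

One should picture $\La$ as the attracting set of Smale's horseshoe map of a disc, with sink $p$, in a disc that is normally hyperbolic of saddle type.

Seeds persist under $C^1$-small perturbations. For (B1)--(B3) one redefines the two walls as the nearby preimages of the faces, and uses the compactness of the set of secant and tangent directions; the constants change only slightly. The intersection in (S1) is transverse, (S2) concerns a compact subset of a basin of attraction inside $\La^+$, and (S3) follows from structural stability.

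\begin{proposition}[Main perturbation proposition]\label{p.main}
Suppose that $f$ has a seed of type $(c,\kappa)$ with box $B$. Let $\cN$ be a neighbourhood of $q$ and let $\ell\ge1$. Then there is a diffeomorphism $g$, arbitrarily $C^1$-close to $f$, with a compact set $V\subset B$ and integers $m,n'\ge1$ such that:
\begin{itemize}
\item[(i)] $g^{n'}(V)\subset\Int V$;
\item[(ii)] $g^m(V)$ is contained in $\cN$ and is disjoint from its first $\ell$ iterates;
\item[(iii)] $g$ has a seed of type $(c,\kappa)$ whose box is contained in $V$.
\end{itemize}
\end{proposition}

\begin{proposition}\label{p.example}
On every closed $4$-manifold and for every $c>0$, some diffeomorphism isotopic to the identity has a seed of type $(c,\kappa)$, for some $\kappa>0$. Its box lies in a trapping region on which volume is contracted.
\end{proposition}

\subsection{Structure of the paper}
Section~\ref{s.theorem} deduces Theorem~\ref{t.main} from the two propositions. Proposition~\ref{p.main} is proved in Section~\ref{s.prop} and Proposition~\ref{p.example} in Section~\ref{s.example}. Section~\ref{s.further} lists what remains open.

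\section{Proof of Theorem~\ref{t.main}}\label{s.theorem}

\subsection{Dimension four}
Let $\cU$ be a small neighbourhood of the diffeomorphism of Proposition~\ref{p.example}. If $V$ satisfies (i), the set
$$A(V)=\bigcup_{0\le i<n'}g^i\Bigl(\bigcap_{k\ge0}g^{kn'}(V)\Bigr)$$
has a basis of trapping neighbourhoods and depends upper semicontinuously on $g$. Each of its orbits visits $g^m(V)$ infinitely often, in the past and in the future. By (ii), it has no periodic orbit of period at most $\ell$. Conclusions (i)--(iii) are open in $g$.

\medskip
\noindent\emph{Step 1: each seed gives two.}
Apply Proposition~\ref{p.main} with $\ell\ge n$, so that $q\notin A(V)$. On a smaller open set of diffeomorphisms, $A(V)$ avoids a fixed neighbourhood $\cN'$ of $q$. The original seed is still there, so we can apply the proposition again, with $\cN'$. The resulting set $A(V')$ is disjoint from $A(V)$, since all its orbits meet $\cN'$.

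\medskip
\noindent\emph{Step 2: the residual set.}
We construct inductively families $\mathcal O_j$ of pairwise disjoint open sets, with dense union in $\cU$, such that $\mathcal O_{j+1}$ refines $\mathcal O_j$. Each member of $\mathcal O_j$ carries $2^j$ sets $V_\omega$, $\omega\in\{0,1\}^j$. They satisfy (i)--(iii) with $\ell\ge j$ and with $\cN$ of diameter less than $1/j$. The sets $A(V_\omega)$ are pairwise disjoint, and $V_{\omega0}\cup V_{\omega1}\subset V_\omega$.

To pass from $j$ to $j+1$, apply Step~1 successively to the $2^j$ seeds. This can be done inside any non-empty open subset of a member of $\mathcal O_j$. So a maximal disjoint family of open sets obtained in this way has dense union.

If $f$ belongs to the residual set $\bigcap_j\bigcup\mathcal O_j$, each $\omega\in\{0,1\}^{\mathbb N}$ defines a decreasing sequence $A_j=A(V_{\omega_1\dots\omega_j})$. Let $Q$ be its intersection. Different sequences $\omega$ give disjoint sets $Q$.

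\medskip
\noindent\emph{Step 3: properties of $Q$.}
The set $Q$ has no periodic point. For each $j$, all its forward and backward orbits visit one and the same set of diameter less than $1/j$, so $Q$ is chain transitive. It has a basis of trapping neighbourhoods. Hence it is a chain recurrence class and a quasi-attractor.

By (S3), $h(f,A_j,\kappa)>c$ for all $j$. Take a finite open cover $\mathcal P$ of $M$ by sets of diameter less than $\kappa$. By subadditivity, at least $e^{cN}$ elements of $\bigvee_{i<N}f^{-i}\mathcal P$ are needed to cover $A_j$, for every $N$. Any family of these elements that covers $Q$ covers $A_j$ for large $j$. Therefore $h_{\rm top}(f|_Q)\ge c$.

Suppose that all components of $Q$ have diameter less than $\kappa$. Then the same holds for some trapping neighbourhood of $Q$, and finitely many of its components cover $A_j$ for large $j$. The orbits of two points of the same component are never $\kappa$-separated in the future. This contradicts $h(f,A_j,\kappa)>c$.

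\subsection{Higher dimensions}
Take the diffeomorphism of $S^4$ given by Proposition~\ref{p.example}. Embed $S^4\times\RR^{d-4}$ in $M$, where $d=\dim M$. Using an isotopy to the identity, extend it to a diffeomorphism of $M$ for which $S^4\times\{0\}$ is a normally hyperbolic attractor.

Every nearby $g$ has an invariant attracting graph $y=\gamma_g(x)$, which depends continuously on $g$ in the $C^1$ topology~\cite{HPS}. So $g$ induces a diffeomorphism $\bar g$ of $S^4$, and $g\mapsto\bar g$ is continuous. This map is also open: in the coordinates $(x,y-\gamma_g(x))$, any diffeomorphism of $S^4$ close to the identity extends, by a cut-off, to a diffeomorphism of $M$ close to the identity. Thus the preimage of a residual set is residual. Quasi-attractors of $\bar g$ give quasi-attractors of $g$. This proves the theorem, with a smaller $\kappa$. \qed

\section{Proof of Proposition~\ref{p.main}}\label{s.prop}

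\begin{proof}[Idea of the proof]
The set $\La^-$ lies in a hypersurface $\cS$. By (S2), a full cross-section of $\cS$ lies in the stable manifold of $p$. A thin slice $E$ of $\cS$ near this section therefore shrinks almost to a point before it leaves $p$. From then on, a single orbit and its derivative control all of $E$. The absence of domination lets us prescribe this derivative along a heteroclinic orbit from $p$ to $q$. In this way we place $E$ inside the hypersurface $\La^+$.

A small displacement off $\La^+$ then makes every point near $E$ spend exactly $b$ iterates near $\La$ and come back. This gives $V$. The displacement can be shaped so that the return map contains a new seed. Since $b$ is chosen last, almost all of the return time is spent near $\La$, and almost no entropy is lost.
\end{proof}

We use Franks' lemma~\cite{Fr} along finite pieces of orbits, the shadowing lemma, and the following results.

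\begin{itemize}
\item[(R1)] For generic $f$, the chain recurrence class of a periodic point is its homoclinic class~\cite{BC1}. If two hyperbolic periodic orbits lie in the same homoclinic class, an arbitrarily small perturbation makes the unstable manifold of the first meet the stable manifold of the second~\cite{Ha}.
\item[(R2)] If the homoclinic class of $q$ has no dominated splitting, then for every $\epsilon_0>0$ there is a periodic orbit homoclinically related to $q$ along which some $\epsilon_0$-perturbation of the derivative has a homothety as first return map~\cite[Lemma~1.9 and Proposition~2.1]{BDP}.
\item[(R3)] Given $\epsilon_0>0$ and a bound on norms, there is $N$ such that every orientation-preserving two-dimensional periodic cocycle with this bound either is $N$-dominated or has an $\epsilon_0$-perturbation with non-real eigenvalues~\cite[Proposition~3.1]{BDP}.
\item[(R4)] Let a compact invariant set have a dominated splitting $E^s\oplus E^{cu}$ with $E^s$ uniformly contracted, and meet each of its strong stable manifolds in a single point. Then it lies in the interior of a locally invariant compact $C^1$ submanifold with boundary, tangent to $E^{cu}$ along the set~\cite{BC2}.
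\item[(R5)] Let two saddles whose indices differ by one form a heterodimensional cycle, and let one of them have a non-trivial homoclinic class. Then an arbitrarily small perturbation has a robust cycle between transitive hyperbolic sets containing their continuations~\cite{BDK}. In particular the two saddles then lie robustly in the same chain recurrence class.
\end{itemize}

\subsection{Notation and preliminaries}\label{s.prelim}

A \emph{passage of length $b$} is an orbit segment $x,\dots,F^b(x)$ with $F^j(x)\in P_0$ for $j<b$. A long passage starts near $\La^+$ and ends near $\La^-$. All but a bounded number of its points lie in any given neighbourhood of $\La$. Conditions (B1)--(B3) have the following standard consequences, by the cone criterion and the graph transform~\cite{HPS}.

\begin{itemize}
\item The preimage of a wall in a branch is a wall, and $\La^+$ is a wall. The $b$-fold preimage $W^{(b)}$ in $P_0$ of a wall $W$ tends to $\La^+$ in the $C^1$ topology. The points between $W_1^{(b)}$ and $W_2^{(b)}$ are exactly the initial points of the passages of length $b$ that end between $W_1$ and $W_2$. Moreover
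\begin{equation}\label{e.gap}
\dist\bigl(W_1^{(b)},W_2^{(b)}\bigr)\ge L^{-b}\dist(W_1,W_2).
\end{equation}
\item The set $\La$ has a dominated splitting $E^s\oplus E^c\oplus E^u$ of dimensions $1,2,1$, with $E^s$ contracted and $E^u$ expanded.
\item At a point of $\La^+$, every vector not tangent to $\La^+$ has a forward iterate in the interior of $C^u$. The vectors whose forward iterates all lie in $C^s$ form a line $E^s$, which is tangent to $\La^+$.
\item Symmetrically, $\La^-$ carries a line field $E^u$ and a hyperplane field $E^{cu}\supset E^u$. Every vector outside $E^{cu}$ has a backward iterate in the interior of $C^s$. A long passage maps $C^u$ close to $E^u$. Through each point of $\La^-$ passes a strong unstable curve, contained in $\La^-$, which joins the two faces.
\end{itemize}
The statements about long passages remain true if, for passages of length $b$, the map $F$ is replaced by a map $F_b$ that tends to $F$ in the $C^1$ topology. From now on $L$ and $\sigma$ are the constants of $P_0$.

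\begin{lemma}\label{l.hypersurface}
No two distinct points of $\La^-$ differ by a vector of $C^s$. There are a compact $C^1$ hypersurface $\cS$, containing $\La^-$ in its interior and tangent to $E^{cu}$ along it, and a constant $C$, such that every passage of length $b$ ends within $C\sigma^b$ of $\cS$.
\end{lemma}

\begin{proof}
By (B3), such a difference would stay in $C^s$ under backward iteration and would grow without bound. This proves the first statement. It follows that each strong stable manifold meets $\La$ only once. So (R4) gives a locally invariant hypersurface $\cS_0\supset\La$.

Near $\La$, the tangent spaces of $\cS_0$ stay away from $C^s$. Hence, if $x$ is near $\La$, $y\in\cS_0$ is near $x$ and $x-y\in C^s$, then $|x-y|\le C\dist(x,\La)$.

Fix a small neighbourhood of $\La$, and $k$ such that for every passage $(x_j)$ the points $x_k,\dots,x_{b-k}$ lie in it. Choose a nearby $y_{b-k}\in\cS_0$ with $x_{b-k}-y_{b-k}$ parallel to the $s$-axis, and let $y_j$ be its backward iterates. Use (B3), local invariance and the bound above. By downward induction on $j\ge k$, the point $y_j$ is in $\cS_0$, the difference $x_j-y_j$ is in $C^s$, and this difference is small. Thus $|x_{b-k}-y_{b-k}|\le C\sigma^{b-2k}$, and we take $\cS=F^k(\cS_0)$.

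Letting $b\to\infty$ shows that $\La^-$ lies in the interior of $\cS$. Backward iterates of vectors tangent to $\cS$ at points of $\La^-$ approach $E^c\oplus E^u$, so these vectors lie in $E^{cu}$.
\end{proof}

\subsection{A heteroclinic orbit with prescribed derivative}\label{s.hetero}

Let $\Gamma=P_1\cap F^{-1}(\La^+)$. It is a wall, and by (S2) it lies in the stable manifold of $p$. Put
$$Z=\bigcup_{0\le i<n}f^i\bigl(\La^+\cup(\La^-\cap P_0)\bigr),\qquad Z'=Z\cup\bigcup_{i\ge0}f^i(\Gamma).$$
These sets are compact, and their only periodic points lie on the orbit of $\La$. A small perturbation supported away from $Z$ changes neither $\La^\pm$ nor the long passages. If it is supported away from $Z'$, it does not change $\Gamma$ or its orbit.

For a wall $W$, let $p(W)$ and $q(W)$ be the points where the strong unstable curves of $p$ and $q$ cross $W$. Let $\alpha(W)$ be a small arc of $W^u_B(q)\cap W$ through $q(W)$.

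Assume for the moment that $F$ is linear in charts near $p$ and $q$. We introduce some further objects.

\medskip
\noindent\emph{Near $p$.} There are coordinates $(\xi,\eta,\tau)\in\CC\times\RR\times\RR$ in which
$$F(\xi,\eta,\tau)=(\rho e^{i\omega}\xi,\lambda\eta,\mu\tau),\qquad |\mu|<\rho<1<|\lambda|.$$
Fix $k$ such that $F^k(\Gamma)$ lies in the local stable manifold $\{\eta=0\}$.

Secants of $\La^-\cap\Gamma$, and tangents of $\cS\cap\Gamma$ along this set, lie outside $C^s\cup C^u$. So near $\La^-$ the surface $\cS\cap\Gamma$ is a graph $s=\varsigma_0(z)$ inside $\Gamma$, with Lipschitz constant less than $1$. Extend $\varsigma_0$ to a $C^1$ function $D\to\Int J$ with Lipschitz constant less than $1$: take a Lipschitz extension, mollify it, and glue it to $\varsigma_0$ with a cut-off. Its graph is a disc $\Sigma\subset\Gamma$, parametrized by $z\in D$, with no secant or tangent in $C^s$. By (B3), no disc $F^j(\Sigma)$ has one either. The $\tau$-axis at $p$ lies in the interior of $C^s$. Hence
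$$\zeta=\xi\circ F^k|_\Sigma\colon D\to\CC$$
is a $C^1$ embedding. We say that $f$ is \emph{normalized} if $F$ is linear near $p$ and $q$ and, in addition, the vector $\zeta(p(\Gamma))-\zeta(q(\Gamma))$ is not tangent to the arc $\zeta(\alpha(\Gamma))$ at $\zeta(q(\Gamma))$.

\medskip
\noindent\emph{Near $q$.} Let $X,Y,S$ be the linear coordinates along the weak unstable, weak stable and strong stable eigenlines, and let $\lambda_q$ be the weak unstable eigenvalue. The wall $\La^+$ is a graph over the $(X,Y,S)$-space, tangent to it along $W^s_{\rm loc}(q)$. Subtracting this graph from the fourth linear coordinate gives a coordinate $U$ with
$$\La^+=\{U=0\},\qquad W^s_{\rm loc}(q)=\{X=U=0\}.$$

By (S1) there is a point $y\in W^u_{\rm loc}(q)\cap W^s_B(p)$, and we may assume $X(y)>0$. The set $W^s_B(p)$ is open in $\La^+$. So there are an interval $I_0$ around $X(y)$ and an integer $j_0$ such that, near $q$,
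\begin{equation}\label{e.basin}
\{U=0,\ X\in\cX\}\subset W^s_B(p),\qquad\text{where }\cX=\bigcup_{j\ge j_0}\lambda_q^{-2j}I_0 .
\end{equation}

\medskip
\noindent\emph{The linear map to be prescribed.} If $f$ is normalized, choose independent real linear forms $\xi_1,\xi_2$ on $\CC$, and write $\zeta_i=\xi_i\circ\zeta$, so that:
\begin{itemize}
\item $\zeta_1(p(\Gamma))=\zeta_1(q(\Gamma))$;
\item both $\zeta_1$ and $\zeta_2$ have non-zero derivative along $\alpha(\Gamma)$ at $q(\Gamma)$;
\item the map $z\mapsto(X,Y)=(\zeta_1(z),\zeta_2(z))$ preserves orientation, when $E^c(q)$ is oriented by its projection to the $z$-plane of the box.
\end{itemize}
Let $C_0=\max|\zeta_1|$. Fix $\delta>0$ with $16\,C_0\delta<\lambda_q^{-2}$, and so small that for every small $\varrho>0$
\begin{equation}\label{e.window}
\varrho\,[v-2C_0\delta,\,v+2C_0\delta]\subset\cX\quad\text{for some }v\in[\lambda_q^{-2}/4,\,1/4].
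\end{equation}
This is possible because $\cX$ is self-similar. Define the injective linear map
$$G(\xi,\eta)=(X,Y,U,S)=\bigl(\eta+\delta\xi_1(\xi),\ \delta\xi_2(\xi),\ 0,\ \eta\bigr).$$

\begin{lemma}\label{l.hetero}
After an arbitrarily small perturbation, $f$ is normalized and there are points $w\in W^u_{\rm loc}(p)\setminus\{p\}$ and $e=f^{m_0}(w)\in W^s_{\rm loc}(q)$ such that:
\begin{itemize}
\item the restriction of $Df^{m_0}(w)$ to the $(\xi,\eta)$-space is a positive multiple of $G$;
\item some point $w_*=f^j(w)$, $0\le j<m_0$, is outside $Z'$.
\end{itemize}
Once the normalization has been made, $e$ can be taken arbitrarily close to $q$.
\end{lemma}

\begin{proof}
We may assume that $f$ is generic. By (S4) and (R1), the homoclinic class of $q$ contains $p$ and has no dominated splitting. Let $O$ be the orbit given by (R2). If $\epsilon_0$ is small, $O$ is not in the orbit of $\La$, where domination persists under $\epsilon_0$-perturbations. So $O$ is disjoint from $Z'$.

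By (R1), a perturbation much smaller than $\epsilon_0$ creates an orbit from $p$ to $O$. There is also a transverse heteroclinic orbit from $O$ to $q$. The linearization lemma of~\cite{Gou} makes the map linear near the orbits of $p$ and $q$, and preserves their local invariant manifolds outside arbitrarily small neighbourhoods. Both connections therefore survive. If necessary, we then turn the tangent of $\zeta(\alpha(\Gamma))$ slightly, by Franks' lemma at a point of the orbit of $q(\Gamma)$. Now $f$ is normalized. The remaining perturbations are supported near $O$, hence away from $Z'$, and do not affect $G$.

Fix $w$ on the first connection, and a point of the second one as close to $q$ as we wish. By the inclination lemma, for large $N$ a perturbation whose size tends to $0$, supported near a point of the first connection close to $O$, has the following effect. The orbit of $w$ follows the first connection, stays very close to $O$ for $2N$ periods, follows the second connection, and reaches a point $e\in W^s_{\rm loc}(q)$ near the chosen one. The derivatives along the initial and final pieces of this orbit stay in compact sets of invertible maps as $N\to\infty$.

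Apply Franks' lemma along the middle piece, in disjoint small balls that avoid the rest of the orbit. By (R2), a perturbation of the derivative of size $O(\epsilon_0)$ makes it a positive homothety over every two periods, composed with any prescribed matrix $\epsilon_0$-close to the identity. For large $N$, every element of a given compact subset of $GL^+(4,\RR)$ is a product of $N$ such matrices. Extend $G$ to an isomorphism of $\RR^4$ with the appropriate orientation. We can then make $Df^{m_0}(w)$ a positive multiple of this extension.
\end{proof}

This was the only use of (S4).

\subsection{A flat homoclinic piece}\label{s.flat}

\begin{lemma}\label{l.flat}
After a further arbitrarily small perturbation, supported away from $Z$, the following holds.
\begin{itemize}
\item[(F1)] There are coordinates $(z,v,t)$ on a region of $B$, with $z\in D$ and $|v|\le1$, in which the level sets $\Gamma_v$ of $v$ are walls. The $3$-ball $E=\{t=0\}$ coincides with $\cS$ near $\La^-$. We write $E_v=E\cap\Gamma_v$.
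\item[(F2)] An iterate $T=f^m$ maps $E$ into $\La^+$, in an arbitrarily small neighbourhood of $e$. One of the sets $f^i(E)$, $0\le i<m$, is disjoint from all the others and from $Z$.
\item[(F3)] The discs $T(E_v)$ have no secant or tangent in $C^s\cup C^u$, and $z\circ T$ preserves orientation on them.
\item[(F4)] There are distinct $v_0,v_1,v_2,v_3\in(-\frac12,\frac12)$ such that, with $p_i=p(\Gamma_{v_i})$:
\begin{itemize}
\item[(a)] $T(p_0)\in W^s_B(p)$, and $T(\alpha(\Gamma_{v_0}))$ crosses $W^s_{\rm loc}(q)$ at a point $T(x_0)$, transversally inside $\La^+$;
\item[(b)] $T(E_{v_1})\subset W^s_B(p)$;
\item[(c)] $T(p_2)\in W^s_{\rm loc}(q)$;
\item[(d)] some $x_3\in\alpha(\Gamma_{v_3})$ has $T(x_3)\in W^s_{\rm loc}(q)$; the line $DT(E^u(x_3))$ is not tangent to $W^s_{\rm loc}(q)$, and the line $DT^{-1}(E^s(T(x_3)))$ is not tangent to $W^u_B(q)$.
\end{itemize}
\end{itemize}
\end{lemma}

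\begin{proof}
The function $v^0=\eta\circ F^k$ is a defining function of $\Gamma$. Its nearby level sets are walls, and $(z,v^0,s)$ are coordinates near $\Gamma$. Near $\La^-\cap\Gamma$ the hypersurface $\cS$ is a graph $s=\varsigma(z,v^0)$. Extend $\varsigma$ to all $z\in D$, with $\varsigma(\cdot,0)=\varsigma_0$, and put $t=s-\varsigma$. For a large integer $a$, define $v$ by
$$v^0=\lambda^{-a}\bigl(\eta(w)+\rho^av\bigr).$$
This gives (F1).

Let $a\to\infty$ along a sequence for which $e^{ia\omega}\to1$. Since $F$ is linear near $p$ and $|\mu|<\rho$, we have on $E$
$$F^{k+a}(z,v)=w+\rho^a\bigl((\zeta(z),v,0)+o(1)\bigr),$$
where $o(1)$ refers to the $C^1$ norm in $(z,v)$. So $T=f^{m_0}\circ F^{k+a}$ satisfies
\begin{equation}\label{e.T}
T(z,v)=e+\varrho\bigl((v+\delta\zeta_1(z),\ \delta\zeta_2(z),\ 0,\ v)+o(1)\bigr),
\end{equation}
where $\varrho$ is a constant multiple of $\rho^a$.

One iterate of $E$ lies in a ball of radius $O(\varrho)$ around $w_*$. The others accumulate only on $Z'$ and on other points of the orbit of $w$, so they avoid this ball. We cancel the $U$-component of the error in~\eqref{e.T} by a perturbation supported in such a ball. Its $C^1$ size is $o(1)$, since rescaling does not change derivatives. Now (F2) holds and~\eqref{e.T} is still valid.

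Secants and tangents of $T(E_v)$ are close to the $(X,Y)$-plane, and hence to $E^c(q)$, because $e$ is close to $q$. With the orientation chosen for $(\zeta_1,\zeta_2)$, this gives (F3).

The existence of $v_1$ follows from~\eqref{e.basin} and~\eqref{e.window}. Put $v_*=-\delta\zeta_1(p(\Gamma))$. The function $v\mapsto\varrho^{-1}X(T(p(\Gamma_v)))$ is continuous and uniformly close to $v-v_*$. So it vanishes at some $v_2$ close to $v_*$, and it takes a value in $\varrho^{-1}\cX$ at some other $v_0$ close to $v_*$. Recall that $\zeta_1(q(\Gamma))=\zeta_1(p(\Gamma))$ and that $\zeta_1$ has non-zero derivative along $\alpha(\Gamma)$. Hence, for every $v$ near $v_*$, the function $X\circ T$ has a simple zero on $\alpha(\Gamma_v)$ near $q(\Gamma_v)$. This proves (a) and (c). It also provides $x_3$, for any third value $v_3$ near $v_*$. These three values differ from $v_1$ by the choice of $\delta$.

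Finally, in the coordinates $(z,v)$, the line $E^u(x_3)$ tends to the $v$-axis as $a\to\infty$. Its image therefore has a non-zero $X$-component. The tangent plane of $W^u_B(q)$ is close to the span of the $v$-axis and of the tangent of $\alpha(\Gamma)$. The line $E^s(T(x_3))$ is the $S$-axis, so by~\eqref{e.T} its preimage is close to a direction with $d\zeta_1\ne0$ and $d\zeta_2=0$. That direction is not in the span, since $\zeta_2$ has non-zero derivative along $\alpha(\Gamma)$. This proves (d).
\end{proof}

From now on $f$, $E$ and $m$ are fixed. By (F2), every $C^1$-small modification of $T$ near $E$ is realized by a $C^1$-small perturbation of $f$ which does not affect long passages.

\subsection{Unfolding the flat piece}\label{s.unfold}

Choose a smooth function $\psi(z,v)$ equal to $v-v_i$ near each level $v_i$, $i=0,1,2$. Near $x_3$, let it be a non-constant affine function which vanishes at $x_3$ and whose differential annihilates the two lines
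$$E^u(x_3)\quad\text{and}\quad DT^{-1}\bigl(E^s(T(x_3))\bigr).$$
Both are tangent to $E$, and they are distinct by (d). The sign of $\psi$ near $x_3$ is chosen in Claim~\ref{c.complex}. Fix a small $\varepsilon>0$, and let $g_1$ be the perturbation of $f$ that replaces $T$ near $E$ by
$$T_1=T+\varepsilon\psi\,\partial_U .$$

The points $x_0$ and $x_3$ are transverse homoclinic points of $q$ for $g_1$. Indeed, a vector tangent to $W^u_B(q)$ is mapped by $DT_1$ into the tangent plane of $W^s_{\rm loc}(q)$ only if $d\psi$ annihilates it and $DT$ maps it into this plane. At $x_0$ such a vector is tangent to $\alpha(\Gamma_{v_0})$, and at $x_3$ it lies in $E^u$. It is zero by (a) and (d).

We now let an even integer $b$ tend to infinity. Constants and the symbol $o(1)$ refer to this limit, with $\varepsilon$ fixed. We consider sequences $g_b\to g_1$ in the $C^1$ topology such that
\begin{equation}\label{e.thin}
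\text{every passage of length $b$ that ends in }\{|v|\le1\}\text{ ends in }\{|t|\le C\sigma^b\}.
\end{equation}
Call such a sequence \emph{admissible}. The constant sequence is admissible by Lemma~\ref{l.hypersurface}. For an admissible sequence we write $F=g_b^n$, $T_b=g_b^m$, and
$$R=F^b\circ T_b=g_b^{n'},\qquad n'=nb+m.$$
We increase $L$ and $\sigma$ slightly, keeping $\sigma L<1$, so that (B3) holds for all large $b$. Put $d_b=(\sigma/L)^{b/2}$. Then $\sigma^b=o(d_b)$ and $d_b=o(L^{-b})$. Define
$$V=\{|v|\le1,\ |t|\le d_b\},\qquad B'=\{|v|\le\tfrac12,\ |t|\le d_b\},\qquad W_v=\Gamma_v^{(b)}.$$
For $i=0,1$, let $P_i'$ be the set of points of $B'$ in a fixed small neighbourhood of the level $v_i$ which $T_b$ maps between $W_{-1/2}$ and $W_{1/2}$.

Along $E_{v_0}$ and $E_{v_1}$ we have $d(U\circ T_1)=\varepsilon\,dv+\beta\,dt$, where $|\beta|\le\beta_0$ for some $\beta_0>0$. We make $B'$ a box with the coordinates
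$$(z,u',s')=\bigl(z,\ \Theta v,\ 4\beta_0\Theta\,t/\varepsilon\bigr),$$
where $\Theta$ is a large constant independent of $b$. Objects attached to $B'$ and $P_0'$ carry a prime.

\begin{claim}\label{c.branches}
For large $b$, the sets $P_0'$ and $P_1'$ are branches of $R$ in $B'$.
\end{claim}

\begin{proof}
The walls $W_{\pm1/2}$ tend to $\{U=0\}$ in the $C^1$ topology. On the kernel of $\varepsilon\,dv+\beta\,dt$ we have $|u'|\le|s'|/4$. So $P_i'$ is bounded by two walls of $B'$, and it converges to $E_{v_i}$. Condition (B1) follows from (B1) for $F$ and from~\eqref{e.thin}.

The form $\varepsilon\,dv+\beta\,dt$ does not vanish on non-zero vectors of ${C^u}'$. Their images under $DT_b$ are thus uniformly transverse to $\La^+$. They enter $C^u$ after a bounded number of steps, are expanded exponentially, and end close to $E^u$. On $E^u$ we have $dt=0$ and $dv\ne0$. This gives (B2) if $\Theta$ is large.

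The map $R$ is $CL^b$-Lipschitz on $P_i'$. Suppose that $x\ne y$ are in $P_i'$ and that $R(x)-R(y)\in{C^s}'$. By~\eqref{e.thin} this difference tends to $0$, and it is uniformly transverse to $\cS$. After a bounded number of backward steps, the difference of the two orbits is therefore in $C^s$. By (B3) it stays in $C^s$ back to the start of the passage, and
$$|R(x)-R(y)|\le C\sigma^b|x-y|.$$
Since $T_b(x)-T_b(y)\in C^s$, (F3) forces $|x-y|\to0$. Let $\nu$ be a limit direction of $x-y$. All forward iterates of $DT_1\nu$ lie in $C^s$, so $\nu\in DT_1^{-1}(E^s)$. This is a continuous line field along $E_{v_i}$. It lies in the kernel of $\varepsilon\,dv+\beta\,dt$, and by (F3) it is not tangent to $E_{v_i}$. Hence $dt$ does not vanish on it, and for large $\Theta$ it satisfies $\max(|z|,|u'|)\le|s'|/4$. So (B3) holds with $\theta=1/3$, because $C^2(\sigma L)^b\to0$.
\end{proof}

\begin{claim}\label{c.sink}
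For large $b$, the map $R$ has a hyperbolic fixed point $p'\in P_0'$ of index $3$, with $p'\to p_0$. It attracts all points of ${\La'}^+$ in a neighbourhood of $p_0$ independent of $b$. Condition \emph{(S2)} holds in $B'$, and $W^u_{B'}(p')$ contains points that tend to $p_2$.
\end{claim}

\begin{proof}
Consider passages of length $b$ whose initial points tend to a compact subset of $W^s_B(p)$. They reach any given neighbourhood of $p$ in bounded time. They can leave it only near the unstable curve of $p$, and they end a bounded time later. So their end points tend to this curve.

Take also a vector whose iterates stay outside $C^u$ along such a passage, except possibly during a bounded number of final steps. Apart from a bounded number of steps, it is close to the stable space of $p$. It is therefore contracted exponentially in $b$. This applies to the $DT_b$-images of vectors tangent to ${\La'}^+$, since $DR$ does not map these vectors into ${C^u}'$.

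By (a), these remarks apply to the part of ${\La'}^+$ that lies over a fixed small $z$-disc around $p_0$. So $R$ contracts this part into an $o(1)$-neighbourhood of $p_0$, which gives $p'$. By (b) they apply to $P_1'$, so $R(P_1')\cap{\La'}^+$ is also $o(1)$-close to $p_0$. This is (S2). Finally, $W^u_{B'}(p')$ crosses $B'$ and is the image of an arc that shrinks to $p_0$. It therefore tends to the unstable curve of $p$.
\end{proof}

\begin{claim}\label{c.horseshoe}
For large $b$, the map $R$ has hyperbolic fixed points $q'\to x_0$ and $r'\to x_3$ of index $2$. They are homoclinically related by $R$-orbits that stay in $B'$ and make a passage of length $b$ at each return. The set $W^u_{B'}(q')$ meets $W^s_{B'}(p')$. There are passages of length $b$ that end in $W^s_{B'}(q')$ and whose initial points tend to $T(p_2)$. For infinitely many even $b$, condition \emph{(S3)} holds for $q'$.
\end{claim}

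\begin{proof}
The orbits of $K$, $x_0$ and $x_3$ form a compact hyperbolic set of $g_1$. The shadowing lemma holds near it, uniformly for all maps close to $g_1$. Form pseudo-orbits from blocks of length $n'$ as follows. A block starts at $x_0$ or $x_3$, follows the forward orbit of that point until it is close to $q$, and then follows the past orbit of $x_0$ or $x_3$ up to that point. The jumps tend to $0$ with $b$.

The shadowing orbits make a passage of length $b$ in each block, and by~\eqref{e.thin} they return to $B'$. This gives $q'$, $r'$ and their homoclinic relation. Orbits that use only $x_0$ lie in $\La'$. If we begin instead with the forward orbit of $T(p_2)\in W^s_{\rm loc}(q)$, we obtain the required passages ending in $W^s_{B'}(q')$.

In the same way, every point of $W^u_B(q)\cap\Gamma_{v_0}$ is a limit of points of $W^u_{B'}(q')$. By (S1), $W^u_B(q)$ accumulates on $p$, and hence on its strong unstable curve. So such a point can be taken as close to $p_0$ as we wish. The strong unstable curves of the approximating points cross ${\La'}^+$ at distance $o(1)$. By Claim~\ref{c.sink}, the crossing points are in $W^s_{B'}(p')$.

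It remains to prove (S3). There is $c_1>c$ such that, for infinitely many $N$, the set $K$ contains an $(nN,\kappa')$-separated set with at least $e^{c_1nN}$ points. Fix a small shadowing accuracy $\delta_1<(\kappa'-\kappa)/2$. As $K$ is transitive, each of its points can be joined to and from $q$ by sufficiently fine pseudo-orbits of bounded length. So each of the separated segments can be inserted in a block from $x_0$ to $x_0$. By waiting at $q$, we arrange that all these blocks have the same even $b=N+O(1)$.

The orbits that shadow arbitrary concatenations of these blocks and of the block of $q'$ form a hyperbolic set $K'\subset\La'$ containing $q'$. It is a factor of a full shift, hence transitive, and for large $N$
$$h(g_b,K',\kappa'-2\delta_1)\ge\frac{c_1nN}{nb+m}>c.\qedhere$$
\end{proof}

\begin{claim}\label{c.complex}
The sign of $\psi$ near $x_3$ and the admissible sequence can be chosen so that, for large $b$:
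\begin{itemize}
\item the two central eigenvalues of $p'$ and all four eigenvalues of $r'$ are non-real;
\item $T_b$ maps a point of $W^u_{B'}(p')$ to the start of a passage of length $b$ that ends in $W^s_{B'}(q')$.
\end{itemize}
\end{claim}

\begin{proof}
Start with $g_b=g_1$. We check that (R3) applies to three invariant plane fields, with $\epsilon_0=o(1)$.

\smallskip
\noindent\emph{The centre plane of $p'$.} By the estimates in Claim~\ref{c.branches}, it tends to the intersection of the kernels of $dt$ and of $\varepsilon\,dv+\beta\,dt$. This intersection is the tangent plane of $E_{v_0}$ at $p_0$. So the centre plane avoids $C^s\cup C^u$ at the end of the passage, and by (F3) also at its start. By the invariance of the cones, it avoids them throughout.

Orient such planes by their projection to the $z$-plane. The sign of $DF$ between two of them is the product of three signs: that of its Jacobian, that of its action on the two halves of $C^u$, and that of its inverse on the two halves of $C^s$. This product is constant on $P_0$. Since $b$ is even, (F3) shows that the first return preserves orientation. In the middle of the passage the plane tends to $E^c(p)$, where the eigenvalues are non-real. So for any $N$, the cocycle on this plane is not $N$-dominated when $b$ is large.

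\smallskip
\noindent\emph{The stable and unstable planes of $r'$.} The angle between them is bounded below. Suppose that the cocycle on the unstable plane were $N$-dominated for infinitely many $b$. In the limit, the homoclinic orbit of $x_3$ would have a dominated splitting of dimensions $3$ and $1$. Its line at $x_3$ is determined by the past, and equals $E^u(x_3)$. Its hyperplane at $T_1(x_3)$ is determined by the future, and is tangent to $\La^+$. But $d\psi$ annihilates $E^u(x_3)$, so $DT_1$ maps this line into that hyperplane, a contradiction. The stable plane is treated in the same way, since $DT_1(E^{cu}(x_3))$ contains $E^s(T_1(x_3))$.

For large even $b$, the sign of the determinant of the first return on the unstable plane does not depend on $b$. It changes with the sign of $\psi$ near $x_3$, and we choose it to be positive. The determinant on the stable plane is then positive too, because $g_1$ preserves orientation.

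\smallskip
By (R3) and Franks' lemma, a perturbation of size $o(1)$ that fixes the orbits of $p'$ and $r'$ gives the first item. For each $b$ its support can be taken as small as we wish, so~\eqref{e.thin} is preserved, with a larger $C$. The new sequence is admissible, and the previous claims apply to it.

These claims give points of $W^u_{B'}(p')$ tending to $p_2$, and passages ending in $W^s_{B'}(q')$ whose initial points tend to $T(p_2)=T_1(p_2)$. We join the two by adding to $T_b$ a translation of size $o(1)$, cut off in a fixed small neighbourhood of $p_2$. This neighbourhood avoids the levels $v_0$, $v_1$ and $v_3$, so the objects already constructed are not affected.
\end{proof}

\subsection{The trapping region, and end of the proof}\label{s.trap}

Take the sequence given by Claim~\ref{c.complex}. At this stage $T_b$ may send most points of $V$ too far from $\La^+$ for them to make a passage of length $b$. We truncate their height.

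Near $e$, each wall $W_v$ is a graph $U=U_v(X,Y,S)$, and $U_v\to0$ in the $C^1$ topology. Write $T_b(z,v,0)=(X,Y,U,S)$. Let $\widehat U$ be the point nearest to $U$ in the interval with end points $U_{-3/4}(X,Y,S)$ and $U_{3/4}(X,Y,S)$, and put
$$\Delta(z,v)=\widehat U-U.$$
Since $U\circ T$ vanishes on $E$, the function $U\circ T_b|_E$ has $C^1$ norm at most $\varepsilon\|\psi\|_{C^1}+o(1)$. Hence, for large $b$, the supremum and the Lipschitz constant of $\Delta$ are at most $3\varepsilon\|\psi\|_{C^1}$. Extend $\Delta$ to a Lipschitz function on a neighbourhood of its domain, mollify it at scale $d_b$, and keep the same name. Let $g$ be the perturbation of $g_b$ that replaces $T_b$ near $E$ by
$$\widehat T=T_b+\Delta\,\partial_U .$$
It is as close to $f$ as we wish, if $\varepsilon$ is small and then $b$ is large.

By~\eqref{e.gap}, the six walls $W_{\pm1/2}$, $W_{\pm3/4}$, $W_{\pm1}$ are separated by at least a constant times $L^{-b}$. On the other hand, the mollification, and moving $t$ within $[-d_b,d_b]$, cause errors $O(d_b)=o(L^{-b})$. This has two consequences for large $b$.

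First, $\widehat T(V)$ lies strictly between $W_{-1}$ and $W_1$. Every point of it makes a passage of length $b$ and ends with $z\in\Int D$, $|v|<1$ and $|t|\le C\sigma^b<d_b$. So $g^{n'}(V)\subset\Int V$, which is (i).

Second, if $x\in V$ and $T_b(x)$ lies between $W_{-1/2}$ and $W_{1/2}$, then $\widehat T=T_b$ near $x$. So the branches $P_0'$, $P_1'$ and all the orbits of Claims~\ref{c.sink}--\ref{c.complex} are unchanged, together with their derivatives. For suitable large $b$, the box $B'\subset V$ satisfies (S1)--(S3) for $g$.

The set $g^m(V)$ is as close as we wish to $e$. This point is not periodic, it can be chosen in $\cN$, and its forward orbit lies in $Z$. This gives (ii).

The saddles $p'$ and $q'$ have indices $3$ and $2$ and form a heterodimensional cycle. The homoclinic class of $q'$ is non-trivial, since it contains $r'$. By (R5), after an arbitrarily small perturbation, $p'$, $q'$ and $r'$ lie robustly in one chain recurrence class. The non-real eigenvalues of $r'$ rule out a dominated splitting of this class with first bundle of dimension $1$ or $3$. Those of $p'$ rule out dimension $2$. This is (S4). All the other properties obtained are open, so they survive this last perturbation. Proposition~\ref{p.main} is proved. \qed

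\section{An example of a seed}\label{s.example}

\begin{proof}[Proof of Proposition~\ref{p.example}]
Sections~\ref{s.flat}--\ref{s.trap} use only (S1)--(S3) and the conclusion of Lemma~\ref{l.hetero}, and they produce a seed. So it is enough to build a map with these properties.

Let $\Psi_0\colon D\to\Int D$ be an orientation-preserving Smale horseshoe map with $N$ legs, where $N$ is even and $\log N>c$. Let $q$ be a fixed point of the horseshoe, and $p$ the sink. We arrange that $p$ has non-real eigenvalues, that $\Psi_0$ is affine near $p$ and $q$, and that $p$ is not on the unstable tangent line of $q$. The unstable manifold of $q$ meets the basin of $p$. Let $\Psi_1$ be a homothety of $D$ onto a small disc around $p$.

In $B=D\times[-1,1]^2$ put $P_0=\{|u|\le1/\lambda\}$ and $P_1=\{|u-\frac12|\le1/\lambda\}$, and define
$$f|_{P_0}=\bigl(\Psi_0(z),\ \lambda u,\ \mu s\bigr),\qquad f|_{P_1}=\bigl(\Psi_1(z),\ \lambda(u-\tfrac12),\ \mu s+\tfrac12\bigr).$$
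Take $\lambda$ large and then $\mu>0$ very small. Then $P_0$ and $P_1$ are branches, with $L=\lambda$ and $\sigma=\mu$, and $f$ contracts volume on them. Conditions (S1)--(S3) hold for some $\kappa>0$, and $f$ is normalized.

The point $w_*=(p,-\frac12,0)$ is on the unstable curve of $p$ and outside $P_0\cup P_1$. The point $(q,0,-\frac12)$ is on the stable manifold of $q$ and outside $f(P_0\cup P_1)$. Let $f$ map a small ball around the first point to a neighbourhood of the second, by an orientation-preserving affine contraction that sends one point to the other. Choose its linear part so that the conclusion of Lemma~\ref{l.hetero} holds.

We have defined $f$ on three disjoint balls, by orientation-preserving embeddings with disjoint images. Place them in a chart of $M$. By isotopy extension, $f$ extends to a diffeomorphism isotopic to the identity that maps some larger ball into its interior. The forward orbit of the resulting set $V$ stays in the three balls, so volume is contracted along it.
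\end{proof}

\section{Further remarks and questions}\label{s.further}

Having a seed in a periodic ball is an open property, and it is invariant under $C^1$ conjugacy. Consider the generic diffeomorphisms of a $4$-manifold that have universal dynamics in the sense of~\cite{BD}, that is, whose return maps on periodic balls meet, up to conjugacy, every open set of orientation-preserving embeddings of the ball into its interior. Each of them has a seed. So it satisfies the three conclusions of Theorem~\ref{t.main}, for some $c,\kappa>0$ depending on the map.

Theorem~\ref{t.main} does not settle the central questions about generic attractors. In particular, it does not decide whether the points that converge to aperiodic classes can form a non-meagre set, or a set of positive volume; see~\cite{BLY}. It does show that a negative answer cannot be obtained by proving that every quasi-attractor with positive entropy is a homoclinic class.

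Our construction uses two dimensions for the horseshoe and two for the normal saddle. We do not know whether aperiodic quasi-attractors with positive entropy occur generically in dimension $3$, nor whether they can be Lyapunov stable for both $f$ and $f^{-1}$.

\end{document}
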